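\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\XX}{\mathcal X}
\newcommand{\LL}{\mathcal L}
\newcommand{\II}{\mathrm{II}}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\title[Rotational symmetry of $\kappa$-solutions]{A short proof of the rotational symmetry of 3-dimensional $\kappa$-solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
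By work of Brendle, Brendle--Daskalopoulos--\v Se\v sum and Bamler--Kleiner, every 3-dimensional $\kappa$-solution that is not a spherical space form is rotationally symmetric.
We give a short proof, which treats compact and non-compact solutions together and does not involve the Bryant soliton.
An explicit barrier reduces the problem to a linear estimate on the asymptotic cylinder.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The regions of large curvature in a 3-dimensional Ricci flow are modeled on $\kappa$-solutions.
These are the complete, non-flat ancient flows $(M,(g_t)_{t\le0})$ that have bounded, non-negative curvature and are $\kappa$-noncollapsed at all scales for some $\kappa>0$.
Perelman \cite{Per1,Per2} described their coarse structure, and predicted that the Bryant soliton is the only non-compact one of positive curvature.

Brendle confirmed this, first for steady solitons \cite{Bre13} and then in general \cite{Bre20}.
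The compact solutions were classified by Brendle, Daskalopoulos and \v Se\v sum \cite{BDS}.
Both classifications rest on the following result.

\begin{Theorem}\label{Thm_main}
A 3-dimensional $\kappa$-solution that is not homothetic to a quotient of the round shrinking sphere is rotationally symmetric.
\end{Theorem}

Rotational symmetry means that $O(3)$ acts on $M$, isometrically for every $g_t$, with 2-spheres as principal orbits.
As usual, $M$ is taken to be orientable.
This only leaves out the shrinking $\RP^2\times\R$, on which $O(3)$ acts with orbits $\RP^2$.

Theorem~\ref{Thm_main} was proved in \cite{Bre20,BDS}, and in a different way by Bamler and Kleiner \cite{BK}.
Both proofs use Brendle's uniqueness theorem for steady solitons, as well as his classification of the rotationally symmetric solutions on $\R^3$, in order to understand the caps of the solution.
Both deduce the compact case from the non-compact one.
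The first proof then combines the Neck Improvement Theorem with a separate improvement argument on the caps.
The second relies on singular Ricci flows and their strong stability \cite{BKstab}.
The proof given here uses none of these results.
Apart from standard analysis, it needs only the facts from Perelman's theory listed in Subsection~\ref{subsec_kappa}.

Let us outline it.
If a vector field $V$ evolves by the heat equation, then $h=\LL_Vg$ solves the linearized Ricci-DeTurck equation.
We measure $h$ against the weight
\begin{equation}\label{eq_W}
 W:=|t|\Big(R-\frac{|{\Ric}|^2}{R}\Big)(1+\ell)^2,
\end{equation}
where $\ell$ is the reduced distance.
In Section~\ref{sec_barrier} we show that $|t|^{1/2}W$ is a barrier for $|h|$ outside a set of the form $\{\ell\le A\}$.
So $h$ is controlled on all of $M$ by its values on this set, which for $t\ll0$ is close to a piece of a round cylinder.
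In Section~\ref{sec_main} we start with the rotation fields of this cylinder, cut off so that they vanish on the caps, and evolve them.
After a finite-dimensional correction, $\sup_M|h|/W$ decreases by a definite factor while $|t|$ decreases by a definite factor.
Starting earlier and earlier, we obtain three Killing fields.
We never need to know that the caps are almost symmetric, or even how many there are.

Several ingredients come from earlier work.
The use of the vector heat equation, of constant mean curvature spheres and of the modes of the cylinder to improve approximate Killing fields is due to Brendle \cite{Bre13,Bre20}; see \cite{BC} for mean curvature flow.
The comparison of $|h|$ with $R$ is due to Anderson and Chow \cite{AC}, and weights built from $R$ are central in \cite{BKstab,BK}.
The quantity $|{\Ric}|^2/R^2$ goes back to Hamilton \cite{Ham82}.
Closest in spirit is the recent work of Li, Qu, Song and Wu \cite{LQSW} on 4-dimensional $\kappa$-solutions asymptotic to $\R^2\times S^2$.
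They also evolve approximate rotations from the asymptotic cylinder and cancel finitely many Gaussian moments.
They control the rest of the manifold by curvature-weighted integral estimates, and they start from the high-order expansions of Bamler and Lai \cite{BL}.
What is new here is the pointwise barrier (\ref{eq_W}) and the resulting linear iteration, which requires no rate of convergence to the cylinder.

\section{Preliminaries}

We write $\tau=-t$ and $\square=\partial_t-\triangle$.
Until Subsection~\ref{subsec_proof} we fix a \emph{simply connected} 3-dimensional $\kappa$-solution $(M,(g_t)_{t\le0})$ that is \emph{not a round sphere}.
Constants may depend on this flow.

\subsection{$\kappa$-solutions and their blow-downs}\label{subsec_kappa}

Let $\ell$ be the reduced distance from a fixed point at time $0$.
It is a positive, locally Lipschitz function on $M\times(-\infty,0)$.
For each $t<0$ let $q_t$ be a minimum point of $\ell(\cdot,t)$.
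We use the following facts from \cite[\S\S7, 11]{Per1} and \cite[\S1]{Per2}.
Detailed proofs are in \cite{KL,MT}; for (\ref{eq_l_growth}) see \cite[Lemma~3.2]{Ye}.

\begin{enumerate}[label=(P\arabic*),leftmargin=*]
\item\label{P_cpt}
We have $R>0$.
For any sequence of points in spacetime, the pointed flows that are rescaled to have $R=1$ at these points subconverge smoothly to a $\kappa$-solution.
In particular, $|\nabla R|\le CR^{3/2}$.

\item\label{P_split}
If a sectional curvature of a 3-dimensional $\kappa$-solution vanishes somewhere, then the solution is a round shrinking $S^2\times\R$, its quotient by $(x,z)\mapsto(-x,-z)$, or $\RP^2\times\R$.

\item\label{P_l}
We have $\ell(q_t,t)\le\frac32$ and
\begin{gather}
 \square\ell\ge\frac{\ell-3/2}{\tau},\qquad |\nabla\ell|^2+R\le\frac{C\ell}{\tau},\label{eq_l}\\
 d_t^2(x,y)\le C\tau\big(1+\ell(x,t)+\ell(y,t)\big).\label{eq_l_growth}
\end{gather}
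The inequalities (\ref{eq_l}) hold in the barrier sense: at each point, $\ell$ is touched from above by smooth functions that satisfy them at that point up to an arbitrarily small error.

\item\label{P_sol}
If $t_i\to-\infty$, then the flows $g_{i,t}:=|t_i|^{-1}g_{|t_i|t}$, $t<0$, based at $q_{t_i}$, subconverge smoothly to a round shrinking space form or to one of the flows in \ref{P_split}.
The functions $\ell_i(\cdot,t):=\ell(\cdot,|t_i|t)$ subconverge locally uniformly to a smooth function $\ov\ell$ with
\[
 \Ric+\nabla^2\ov\ell=\frac{g}{2\tau},\qquad
 \partial_t\ov\ell=|\nabla\ov\ell|^2,\qquad
 \tau\big(2\triangle\ov\ell-|\nabla\ov\ell|^2+R\big)+\ov\ell=3 .
\]
\end{enumerate}

The limit in \ref{P_sol} is not a space form.
Otherwise $M$ would be compact and hence round, because the condition $\Ric\ge cRg$ is preserved for every $c<\frac13$ \cite{Ham82}.
The limit also contains no embedded $\RP^2$, because closed surfaces in a simply connected 3-manifold are two-sided and therefore orientable.
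So it is the cylinder $S^2\times\R$, and after a translation in $z$ the equations in \ref{P_sol} give
\begin{equation}\label{eq_cyl}
 \ov g_t=dz^2+\sigma_t,\qquad \sigma_t=2\tau\,g_{S^2},\qquad \ov\ell=1+\frac{z^2}{4\tau}.
\end{equation}

We call $t_i\to-\infty$ a \emph{blow-down sequence} if this convergence holds without passing to a subsequence.
For large $i$ we then identify compact subsets of $S^2\times\R$ with subsets of $M$.
By (\ref{eq_l_growth}) and the convergence of $\ell_i$, for any $A<\infty$, any $\theta\in(0,1)$ and large $i$,
\begin{equation}\label{eq_core}
 \{\ell_i(\cdot,t)\le A\}\subset S^2\times\{z^2\le4A\tau\}\qquad\text{for all }t\in[-1,-\theta].
\end{equation}
Similarly, for fixed $t<0$ the points $q_{|t_i|t}$ approach $S^2\times\{0\}$.

A neck that is close enough to a round cylinder has a canonical foliation by spheres of constant mean curvature (CMC), obtained from the implicit function theorem \cite{Ham97}.
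The leaves converge smoothly to the slices as the metric converges to the cylinder.
For $t\ll0$ let $\Sigma_t$ be the leaf through $q_t$ with respect to $g_t$, and let $\nu$ be its unit normal.
Along a blow-down sequence, $\Sigma_{|t_i|t}$ converges smoothly to $S^2\times\{0\}$ for each fixed $t<0$.

\subsection{Lie derivatives and the linearized Ricci-DeTurck equation}

Let $\Rm(h)_{ij}=R_{ikjl}h^{kl}$, with the sign for which $\Rm(g)=\Ric$, and let $\nabla_th=\partial_th+\Ric\circ h+h\circ\Ric$.
The \emph{linearized Ricci-DeTurck equation}, or Lichnerowicz heat equation, for a symmetric 2-tensor is
\begin{equation}\label{eq_L}
 \nabla_th=\triangle h+2\Rm(h).
\end{equation}
Equivalently, $\partial_th=\triangle_Lh$.
The Ricci tensor is a solution.
The next two lemmas are known, see \cite{Bre20} and \cite{AC} respectively, and we include their proofs.

\begin{Lemma}\label{Lem_Lie}
If $\partial_tV=\triangle V+\Ric(V)$, then $h=\LL_Vg$ solves (\ref{eq_L}), and
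\begin{equation}\label{eq_dtV}
 \partial_tV=\Div h-\tfrac12\nabla\tr h .
\end{equation}
\end{Lemma}

\begin{proof}
Commuting derivatives gives $\triangle V+\Ric(V)=\Div h-\frac12\nabla\tr h=:X$.
The linearization of $-2\Ric$ in the direction $h$ is $\triangle_Lh-\LL_Xg$.
By diffeomorphism invariance it also equals $\LL_V(-2\Ric)$.
Hence $\partial_th=\LL_V(-2\Ric)+\LL_Xg=\triangle_Lh$.
\end{proof}

\begin{Lemma}\label{Lem_AC}
Every symmetric 2-tensor $h$ satisfies $\langle\Rm(h),h\rangle\le R^{-1}|{\Ric}|^2|h|^2$.
So solutions of (\ref{eq_L}) satisfy $\square|h|\le2R^{-1}|{\Ric}|^2|h|$ wherever $h\ne0$.
\end{Lemma}

\begin{proof}
Diagonalize $\Ric$, and let $K_{ij}\ge0$ be the sectional curvatures of the coordinate planes, with $K_{ii}=0$.
Then
\[
 \langle\Rm(h),h\rangle=\sum_{i\ne j}K_{ij}(h_{ii}h_{jj}-h_{ij}^2)\le\lambda|h|^2,
\]
where $\lambda\ge0$ is the largest eigenvalue of the matrix $(K_{ij})$.
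Let $s_1,s_2,s_3$ be the elementary symmetric functions of $K_{12},K_{13},K_{23}$.
The characteristic polynomial of this matrix is $p(x)=x^3-(s_1^2-2s_2)x-2s_3$.
Set $x_0:=|{\Ric}|^2/R=s_1-s_2/s_1$.
Then $x_0\ge\frac23s_1$ and $x_0^2-(s_1^2-2s_2)=s_2^2/s_1^2$.
So $p$ is increasing on $[x_0,\infty)$, and $p(x_0)=x_0s_2^2/s_1^2-2s_3\ge0$ because $s_2^2\ge3s_1s_3$.
Thus $\lambda\le x_0$.
The second statement follows from Kato's inequality.
\end{proof}

\subsection{Decay on the round cylinder}

Consider the cylinder (\ref{eq_cyl}), and let $\mu_t$ be the probability measure proportional to $e^{-z^2/4\tau}d\mathrm{vol}_{\ov g_t}$.
Let $u_1,u_2,u_3$ be the coordinate functions of $S^2\subset\R^3$, and set
\[
 k_0:=dz^2,\qquad k_j:=u_j\,\sigma_t\quad(j=1,2,3).
\]

\begin{Lemma}\label{Lem_cyl}
Let $(h_t)_{t\in(-1,t_0]}$, $t_0<0$, solve (\ref{eq_L}) on the cylinder.
Assume that $|h|\le C(1+z^2)^2$ for some $C$, and that $h_t$ converges weakly to a tensor $h_{-1}$ as $t\searrow-1$.
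Assume also that:
\begin{enumerate}[label=(\roman*)]
\item $h_{-1}$ is orthogonal to $k_0,\dots,k_3$ in $L^2(\mu_{-1})$.
\item $\int_{S^2\times\{z\}}\langle h_t,\sigma_t\rangle=0$ for all $z$ and all $t>-1$.
\end{enumerate}
Then $\tau^{-1}\int|h_t|^2d\mu_t$ is non-increasing on $(-1,t_0]$.
\end{Lemma}

\begin{proof}
By interior estimates, the derivatives of $h$ grow polynomially for $t>-1$.
Since $\mu_t$ solves the conjugate heat equation, any two such solutions of (\ref{eq_L}) satisfy
\[
 \frac d{dt}\int\langle h,k\rangle\,d\mu_t=-2Q(h,k),\qquad
 Q(h,k):=\int\big(\langle\nabla h,\nabla k\rangle-2\langle\Rm(h),k\rangle\big)d\mu_t .
\]
The tensors $k_j$ are independent of $z$ and satisfy $\nabla_tk_j=0=\triangle k_j+2\Rm(k_j)$.
So $Q(h,k_j)=0$, and $h_t$ is orthogonal to $k_0,\dots,k_3$ at all times.

Let $K=1/(2\tau)$ be the curvature of the spheres.
It remains to show that $Q(h,h)\ge K\int|h|^2d\mu_t$.
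Write
\[
 h=a\,dz^2+(\omega\otimes dz+dz\otimes\omega)+b\,\sigma_t+\psi,
\]
where the 1-form $\omega$ and the traceless tensor $\psi$ are tangent to the spheres.
This splitting is orthogonal and parallel, and $\Rm(h)=K(b\,\sigma_t-\psi)$.
So we can treat the summands separately.
On the spheres, $-\triangle$ has eigenvalues $0,2K,6K,\dots$ on functions, and the eigenspace of $2K$ is spanned by the $u_j$.
On the $\R$-factor, the Gaussian Poincar\'e inequality gives the spectral gap $K$.

The function $a$ has $\mu_t$-mean zero, so the bound follows from these gaps.
For $\omega$ it holds because the connection Laplacian on 1-forms on the spheres has lowest eigenvalue $K$.
For $\psi$ the curvature term alone contributes $2K$.
By (ii) we have $b=\sum_jb_j(z)u_j+b'$, where $b'$ consists of spherical harmonics of degree at least $2$.
For $b'$ we gain $6K-2K$.
For $b_j(z)u_j$ the spherical derivatives cancel the curvature term.
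Since $b_j$ has Gaussian mean zero, the Poincar\'e inequality gives the bound.
\end{proof}

\subsection{Almost Killing fields}

We call $\int_\Sigma\langle V,\nu\rangle$ the \emph{flux} of $V$ through a closed surface $\Sigma$.
If $\Sigma$ has constant mean curvature $H$, then the first variation formula for area reads
\begin{equation}\label{eq_area}
 \int_\Sigma\tr_\Sigma(\LL_Vg)=2H\int_\Sigma\langle V,\nu\rangle .
\end{equation}

\begin{Lemma}\label{Lem_tangent}
If $t\ll0$ and $V$ has zero flux through $\Sigma_t$, then $h=\LL_Vg_t$ satisfies
\[
 \tau^{-1/2}\sup_{\Sigma_t}|\langle V,\nu\rangle|\le C\sup_{\Sigma_t}\big(|h|+\tau^{1/2}|\nabla h|\big).
\]
\end{Lemma}

\begin{proof}
Rescale so that $\tau=1$.
Let $v=\langle V,\nu\rangle$, and let $\phi_s$ be the local flow of $V$.
The mean curvature of $\phi_s(\Sigma_t)$ with respect to $g_t$ equals that of $\Sigma_t$ with respect to $\phi_s^*g_t$.
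Differentiate at $s=0$.
The tangential part of $V$ does not contribute, as $H$ is constant, so
\[
 \big|\triangle_{\Sigma_t}v+\big(|\II|^2+\Ric(\nu,\nu)\big)v\big|\le C\big(|\nabla h|+|\II|\,|h|\big).
\]
Since $v$ has mean zero and $\Sigma_t$ is almost round, $\sup|v|\le C\sup|\triangle_{\Sigma_t}v|$.
The coefficient $|\II|^2+\Ric(\nu,\nu)$ tends to $0$ as $t\to-\infty$, so the term containing it can be absorbed.
\end{proof}

\begin{Lemma}\label{Lem_Korn}
Let $g_i\to g$ be locally smoothly converging metrics on a connected 3-manifold, and let $\Sigma_i\to\Sigma$ be smoothly converging closed surfaces.
Suppose that $\LL_{V_i}g_i\to0$ locally uniformly and that $\int_{\Sigma_i}|V_i|^2$ is bounded.
Then a subsequence of $V_i$ converges locally uniformly to a Killing field of $g$.
\end{Lemma}

\begin{proof}
Let $\Omega\supset\Sigma$ be a connected finite union of relatively compact coordinate balls.
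In coordinates, $\LL_Vg_i$ is the Euclidean symmetrized derivative of the 1-form dual to $V$, plus terms of order zero.
So Korn's inequality in $L^4$ (see \cite{DM}) gives, uniformly in $i$,
\[
 \|V\|_{W^{1,4}(\Omega)}\le C\big(\|\LL_Vg_i\|_{L^4(\Omega)}+\|V\|_{L^4(\Omega)}\big).
\]
As $W^{1,4}$ embeds compactly into $C^0$, it suffices to bound $\sup_\Omega|V_i|$.
If this were unbounded, then $V_i/\sup_\Omega|V_i|$ would subconverge uniformly to a non-zero Killing field on $\Omega$ that vanishes on $\Sigma$.
But along $\Sigma$ the derivative of this field is skew-symmetric of rank at most one, hence zero.
So the field vanishes identically, a contradiction.
\end{proof}

\section{A barrier for the linearized Ricci-DeTurck flow on $\kappa$-solutions}\label{sec_barrier}

Set
\[
 P:=\frac{\Ric}{R},\qquad \Phi:=R\,(1-|P|^2),\qquad m:=1+\ell,
\]
so that the weight (\ref{eq_W}) is $W=\tau\,\Phi\,m^2$.
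The eigenvalues of $P$ lie in $[0,\frac12]$ and sum to $1$, so $|P|^2\le\frac12$ and $\frac12R\le\Phi\le R$.
The weight is invariant under parabolic rescaling.
Along a blow-down sequence, the weights $W_i$ of the flows $g_i$ converge locally uniformly to
\[
 \ov W=\tfrac12\big(2+z^2/4\tau\big)^2\ge2 .
\]
The goal of this section is the following maximum principle.

\begin{Proposition}\label{Prop_max}
There are constants $A,B<\infty$ such that every bounded solution $h$ of (\ref{eq_L}) on $M\times[t_1,t_2]$, $t_2<0$, has the following properties.
\begin{enumerate}[label=(\alph*)]
\item The function $\tau^{B}|h|/W$ attains its supremum at time $t_1$.
\item The function $\tau^{-1/2}|h|/W$ attains its supremum at time $t_1$ or at a point where $\ell\le A$.
\end{enumerate}
\end{Proposition}

The simpler weight $\tau Rm^2$ would produce a cross term $\langle\nabla R,\nabla\ell\rangle$, which is small on necks but not on caps.
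The factor $1-|P|^2$ contributes a good term $|\nabla P|^2$, and the second assertion of the next lemma lets us use it to absorb the cross term.

\begin{Lemma}\label{Lem_Phi}
We have
\begin{equation}\label{eq_Phi}
 \frac{\square\Phi}{\Phi}\ge\frac{2|{\Ric}|^2}{R}+2|\nabla P|^2 .
\end{equation}
Moreover, for every $\eta>0$ there is a constant $C_\eta<\infty$ such that
\begin{equation}\label{eq_gradPhi}
 |\nabla\log\Phi|\le\eta\sqrt R+C_\eta|\nabla P| .
\end{equation}
\end{Lemma}

\begin{proof}
Since $\Ric$ solves (\ref{eq_L}) and $\square R=2|{\Ric}|^2$, we have
\[
 \nabla_tP=\triangle P+2\nabla_{\nabla\log R}P+2\Rm(P)-\frac{2|{\Ric}|^2}{R}P .
\]
By Lemma~\ref{Lem_AC}, this implies $\square|P|^2-2\langle\nabla\log R,\nabla|P|^2\rangle\le-2|\nabla P|^2$.
Therefore
\[
 \square\Phi=(1-|P|^2)\,\square R-R\,\square|P|^2+2\langle\nabla R,\nabla|P|^2\rangle
 \ge\frac{2|{\Ric}|^2}{R}\,\Phi+2R\,|\nabla P|^2,
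\]
which gives (\ref{eq_Phi}).

As $|\nabla\log(1-|P|^2)|\le3|\nabla P|$, it is enough to prove (\ref{eq_gradPhi}) with $R$ in place of $\Phi$.
Suppose that this fails for some $\eta$.
Then there are points at which, after rescaling, $R=1$ and $|\nabla R|>\eta+i\,|\nabla P|$, $i=1,2,\dots$.
By \ref{P_cpt} we obtain a limiting $\kappa$-solution with a point at which $\nabla P=0$ and $\nabla R\neq0$.
The contracted Bianchi identity says that
\[
 \Div P=\big(\tfrac12g-P\big)(\nabla\log R).
\]
So $\frac12$ is an eigenvalue of $P$ at this point, which means that a sectional curvature vanishes there.
By \ref{P_split} the limit is locally a round cylinder, contradicting $\nabla R\ne0$.
\end{proof}

\begin{Lemma}\label{Lem_W}
There is a constant $B\in(0,\infty)$ such that, in the barrier sense,
\[
 \frac{\square W}{W}\ge\frac{2|{\Ric}|^2}{R}+\frac1\tau\Big(\frac34-\frac Bm\Big).
\]
\end{Lemma}

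\begin{proof}
Since $W$ is increasing in $\ell$, we may replace $\ell$ by an upper barrier and compute as if it were smooth:
\[
 \frac{\square W}{W}=-\frac1\tau+\frac{\square\Phi}{\Phi}+\frac{2\,\square m}{m}-\frac{2|\nabla m|^2}{m^2}-4\Big\langle\nabla\log\Phi,\frac{\nabla m}{m}\Big\rangle .
\]
By (\ref{eq_l}) there is a constant $C_0$ with $|\nabla m|^2+R\le C_0m/\tau$, and
\[
 \frac{2\,\square m}{m}-\frac{2|\nabla m|^2}{m^2}\ge\frac2\tau-\frac{5+2C_0}{\tau m}.
\]
By (\ref{eq_gradPhi}) with $\eta=1/(16C_0)$,
\[
 4\,|\nabla\log\Phi|\,\frac{|\nabla m|}{m}
 \le4\bigg(\eta\sqrt{\frac{C_0m}\tau}+C_\eta|\nabla P|\bigg)\sqrt{\frac{C_0}{\tau m}}
 \le\frac1{4\tau}+2|\nabla P|^2+\frac{2C_0C_\eta^2}{\tau m}.
\]
Together with (\ref{eq_Phi}), this proves the lemma with $B=5+2C_0+2C_0C_\eta^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_max}]
Let $d$ be the distance to a fixed point.
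By \ref{P_cpt} the function $R^{-1/2}$ is uniformly Lipschitz, so $R\ge c(1+d)^{-2}$ on $M\times[t_1,t_2]$, for some $c>0$ that may depend on the interval.
By (\ref{eq_l_growth}) we also have $m\ge c(1+d)^2$.
Hence $W\to\infty$ at spatial infinity, and for every $\alpha\in\R$ the function $|h|/(\tau^\alpha W)$ attains its supremum.

Suppose that the supremum is positive and is attained at a time $t>t_1$.
At this point $\square|h|/|h|\ge\square(\tau^\alpha W)/(\tau^\alpha W)$, again with $\ell$ replaced by an upper barrier.
Lemmas~\ref{Lem_AC} and \ref{Lem_W} then give
\[
 0\ge\frac34-\alpha-\frac Bm .
\]
For $\alpha=-B$ this is impossible, because $m\ge1$.
For $\alpha=\frac12$ it implies $\ell\le4B=:A$.
\end{proof}

\section{The main argument}\label{sec_main}

\subsection{Measuring the asymmetry}

Let $\XX$ be the space of smooth vector fields on $M$ that are bounded together with all their covariant derivatives.
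By Shi's estimates, $\XX$ does not depend on the time at which this is measured, and the equation $\partial_tV=\triangle V+\Ric(V)$ can be solved forward in time within $\XX$.

\begin{Definition}
For $t\ll0$ and $V,V'\in\XX$ set
\[
 N_t(V):=\sup_M\frac{|\LL_Vg_t|}{W(\cdot,t)}+\tau^{-1/2}\sup_{\Sigma_t}|\langle V,\nu\rangle|,\qquad
 (V,V')_t:=\tau^{-2}\int_{\Sigma_t}\langle V,V'\rangle .
\]
The \emph{asymmetry} $\beta(t)$ is the infimum of $\max_aN_t(V^a)$ over all triples $V^1,V^2,V^3\in\XX$ that are orthonormal with respect to $(\cdot,\cdot)_t$.
\end{Definition}

The seminorm $N_t$ and the form $(\cdot,\cdot)_t$ do not change if we rescale the flow parabolically and keep the vector fields fixed.
For the rest of the paper, fix a compactly supported cutoff function $\chi:\R\to[0,1]$ that equals $1$ near $0$.

\begin{Lemma}\label{Lem_start}
We have $\beta(t)\to0$ as $t\to-\infty$.
\end{Lemma}

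\begin{proof}
It suffices to consider a blow-down sequence $t_i$.
Let $J^1,J^2,J^3$ be rotation fields of the cylinder that are orthonormal in $L^2(S^2\times\{0\},\sigma_{-1})$, and let $V^a=\chi(z/\rho)J^a$.
The Gram matrix of the $V^a$ with respect to $(\cdot,\cdot)_{t_i}$ tends to the identity, and $\limsup_iN_{t_i}(V^a)\le C/\rho$.
Orthonormalizing gives $\limsup_i\beta(t_i)\le C/\rho$, where $\rho$ is arbitrary.
\end{proof}

\begin{Lemma}\label{Lem_zero}
If $\beta(t)=0$, then $O(3)$ acts isometrically on $(M,g_t)$.
The action has at most two fixed points, and their complement is a warped product $dr^2+f(r)^2g_{S^2}$ over an open interval, with the standard action on $S^2$.
\end{Lemma}

\begin{proof}
Applying Lemma~\ref{Lem_Korn} to a minimizing sequence, we obtain three linearly independent Killing fields of $g_t$ that are tangent to $\Sigma_t$.
Let $G$ be the identity component of the group of isometries of $(M,g_t)$ that preserve $\Sigma_t$.
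Its elements preserve $\nu$, so $G$ acts effectively on $\Sigma_t$.
As $\dim G\ge3$, the sphere $\Sigma_t$ is round and $G=SO(3)$.

So the action on $M$ has cohomogeneity one, with principal orbit $\Sigma_t$.
Any non-principal orbit is a point or an $\RP^2$.
Since $M$ is simply connected, no $\RP^2$ occurs and the orbit space is an interval.
The distance along the normal geodesics now gives the warped product form.
The antipodal map of $S^2$ is an isometry of the warped product, and it extends over the fixed points.
\end{proof}

\subsection{The improvement estimate}

The following proposition is linear in nature.
Note that it assumes no bound on the vector fields themselves.

\begin{Proposition}\label{Prop_improve}
There is a constant $\theta\in(0,\frac12)$ with the following property.
Let $t_i$ be a blow-down sequence, and let $V_i\in\XX$ satisfy $N_{t_i}(V_i)\le1$.
Then, after passing to a subsequence, there are $V_i'\in\XX$ such that $N_{\theta t_i}(V_i')\le\frac1{10}$ and such that the sequence $V_i'-V_i$ is uniformly bounded on every compact subset of $S^2\times\R$.
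\end{Proposition}

\begin{proof}
We work with the rescaled flows $g_i$ on $[-1,-\theta]$, and we pass to subsequences without comment.
The constant $\theta$ will be chosen at the end.
The letter $C$ denotes constants that depend neither on $\theta$ nor on the sequences.
In contrast, \emph{bounded} means bounded independently of $i$, by a constant that may depend on $\theta$ and on the compact set in question.

\medskip
\textit{Step 1: Removing the neutral modes.}
On the cylinder at time $-1$ consider the vector fields $Y_0:=\chi(z)z\,\partial_z$ and $Y_j:=\chi(z)\nabla u_j$, $j=1,2,3$.
Then
\[
 \LL_{Y_0}\ov g_{-1}=2(\chi z)'dz^2,\qquad
 \LL_{Y_j}\ov g_{-1}=-\chi u_j\sigma_{-1}+\chi'\,(dz\otimes du_j+du_j\otimes dz).
\]
So the $4\times4$ matrix of $L^2(\mu_{-1})$-products of these tensors with $k_0,\dots,k_3$ is diagonal.
It is invertible, because $\int2(\chi z)'d\mu_{-1}=\int\chi z^2d\mu_{-1}>0$ and $\int\chi u_j^2\,d\mu_{-1}>0$.

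The tensors $\LL_{V_i}g_{i,-1}$ converge locally weak-$*$ to a tensor of norm at most $\ov W(\cdot,-1)$.
Hence there are constants $c_j$ with $|c_j|\le C$ such that, for
\[
 V_{i,-1}:=V_i-\sum_{j=0}^3c_jY_j,
\]
the weak limit $h_{-1}$ of $\LL_{V_{i,-1}}g_{i,-1}$ is orthogonal to $k_0,\dots,k_3$.
For large $i$ we have $N_{t_i}(V_{i,-1})\le C$.

\medskip
\textit{Step 2: Evolving the vector fields.}
Let $(V_{i,t})_{t\in[-1,-\theta]}$ solve $\partial_tV=\triangle V+\Ric(V)$ on $(M,g_i)$ with initial value $V_{i,-1}$, and set $h_{i,t}:=\LL_{V_{i,t}}g_{i,t}$.
By Lemma~\ref{Lem_Lie} and Proposition~\ref{Prop_max}(a),
\begin{equation}\label{eq_apriori}
 |h_i|\le C\tau^{-B}W_i\qquad\text{on }M\times[-1,-\theta].
\end{equation}
By interior estimates, $(1+t)^{n/2}|\nabla^nh_i|$ is bounded on compact subsets of the cylinder, for each $n$.
Since $(1+t)^{-1/2}$ is integrable, (\ref{eq_dtV}) shows that
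\begin{equation}\label{eq_static}
 V_{i,t}-V_i\ \text{ is bounded on compact subsets of }S^2\times\R .
\end{equation}

Moreover, for $t>-1$ the tensors $h_i$ converge locally smoothly to a solution $h$ of (\ref{eq_L}) on the cylinder with $|h|\le C\tau^{-B}\ov W$.
By (\ref{eq_L}) and (\ref{eq_apriori}), the integral of $h_{i,t}$ against a compactly supported smooth tensor is Lipschitz in $t\in[-1,-\theta]$, uniformly in $i$.
So $h_t\to h_{-1}$ weakly as $t\searrow-1$.

\medskip
\textit{Step 3: Excluding changes of the radius.}
Fix $t\in(-1,-\theta]$ and $z_0\in\R$.
Let $\Sigma_i'$ be CMC spheres for $g_{i,t}$ that converge smoothly to $S^2\times\{z_0\}$.
We claim that the flux of $V_{i,t}$ through $\Sigma_i'$ with respect to $g_{i,t}$ is bounded.

Indeed, by (\ref{eq_static}) and $N_{t_i}(V_i)\le1$, the restriction of $V_{i,t}$ to $\Sigma_{t_i}$ is the sum of a tangential field and a bounded field.
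A tangential field has zero flux with respect to any metric.
So the flux through $\Sigma_{t_i}$ is bounded.
Both $\Sigma_{t_i}$ and $\Sigma_i'$ are graphs over $S^2$, and $\Div V_{i,t}=\frac12\tr h_{i,t}$ is bounded in the region between them.
The claim follows from the divergence theorem.

The mean curvature of $\Sigma_i'$ tends to zero, so (\ref{eq_area}) yields
\[
 \int_{S^2\times\{z_0\}}\langle h_t,\sigma_t\rangle=\lim_{i\to\infty}\int_{\Sigma_i'}\tr_{\Sigma_i'}h_{i,t}=0 .
\]

\medskip
\textit{Step 4: Decay.}
We have now verified the hypotheses of Lemma~\ref{Lem_cyl}.
Since $|h|\le C\tau^{-B}\ov W$, we have $\limsup_{t\searrow-1}\int|h_t|^2d\mu_t\le C$.
So the lemma gives $\int|h_t|^2d\mu_t\le C\tau$ for all $t\in(-1,-\theta]$.
Scale-invariant interior estimates turn this into
\begin{equation}\label{eq_decay}
 |h|+\tau^{1/2}|\nabla h|\le C\tau^{1/2}\qquad\text{for }z^2\le4A\tau,\quad t\in[-\tfrac12,-\theta].
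\end{equation}
By (\ref{eq_core}), for large $i$ we therefore have $|h_i|\le C\tau^{1/2}W_i$ at all points with $\ell_i\le A$ and $t\in[-\frac12,-\theta]$.
By (\ref{eq_apriori}), a bound of the same form holds on $M\times[-1,-\frac12]$.
Proposition~\ref{Prop_max}(b) extends it to all of $M\times[-1,-\theta]$.
In particular,
\begin{equation}\label{eq_global}
 |h_{i,-\theta}|\le C\theta^{1/2}\,W_i(\cdot,-\theta)\qquad\text{on }M .
\end{equation}

\medskip
\textit{Step 5: Removing the translation.}
For $\rho\ge1$ let $Z:=\chi(z/\rho)\partial_z$.
The flux of $Z$ through $\Sigma_{\theta t_i}$ converges to a non-zero limit, and by Step~3 the flux of $V_{i,-\theta}$ is bounded.
So there are bounded numbers $b_i$, independent of $\rho$, such that
\[
 V_i':=V_{i,-\theta}-b_iZ
\]
has zero flux through $\Sigma_{\theta t_i}$.
The tensor $\LL_Z\ov g_{-\theta}=2\rho^{-1}\chi'(z/\rho)\,dz^2$ vanishes near $z=0$.
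Fix $\rho$ so large that its norm, multiplied by $\sup_i|b_i|$, is at most $\theta^{1/2}$.
By (\ref{eq_global}) and (\ref{eq_decay}), for large $i$ the tensor $h_i':=\LL_{V_i'}g_{i,-\theta}$ satisfies
\[
 |h_i'|\le C\theta^{1/2}W_i(\cdot,-\theta)\ \text{ on }M,\qquad
 |h_i'|+\theta^{1/2}|\nabla h_i'|\le C\theta^{1/2}\ \text{ on }\Sigma_{\theta t_i}.
\]
Lemma~\ref{Lem_tangent} now gives $N_{\theta t_i}(V_i')\le C\theta^{1/2}$, which is at most $\frac1{10}$ if $\theta$ is small enough.
The bound on $V_i'-V_i$ follows from (\ref{eq_static}).
\end{proof}

\begin{Corollary}\label{Cor_decay}
For $t\ll0$ we have $\beta(\theta t)\le\frac12\beta(t)$.
\end{Corollary}

\begin{proof}
Otherwise there is a blow-down sequence $t_i$ with $\delta_i:=\beta(\theta t_i)>\frac12\beta(t_i)$.
Then $\delta_i>0$, and $\delta_i\to0$ by Lemma~\ref{Lem_start}.
Choose triples $V_i^a$ that are orthonormal for $(\cdot,\cdot)_{t_i}$ and satisfy $N_{t_i}(V_i^a)\le2\delta_i$.
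By Lemma~\ref{Lem_Korn} they subconverge locally uniformly to Killing fields $J^a$ of $\ov g_{-1}$.
These are tangent to $S^2\times\{0\}$, so they are rotation fields.

Applying Proposition~\ref{Prop_improve} to $V_i^a/(2\delta_i)$ for $a=1,2,3$, we obtain fields $\widehat V_i^a\in\XX$ with $N_{\theta t_i}(\widehat V_i^a)\le\frac15\delta_i$ that also converge locally uniformly to $J^a$.
For rotation fields, the product $\tau^{-2}\int_{S^2\times\{0\}}\langle J^a,J^b\rangle$, taken with respect to $\ov g_t$, does not depend on $t$.
So the Gram matrix of the $\widehat V_i^a$ with respect to $(\cdot,\cdot)_{\theta t_i}$ tends to the identity.
Orthonormalizing gives $\delta_i\le(\frac15+o(1))\delta_i$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm_main}}\label{subsec_proof}

\begin{proof}[Proof of Theorem~\ref{Thm_main}]
Suppose first that $M$ is simply connected and not round.
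For $t\ll0$, Corollary~\ref{Cor_decay} gives $\beta(t)\le2^{-n}\beta(\theta^{-n}t)$ for all $n$.
So $\beta(t)=0$ by Lemma~\ref{Lem_start}, and Lemma~\ref{Lem_zero} provides the desired action at time $t$.
Complete Ricci flows of bounded curvature are unique both forward and backward in time \cite{CZ,Kot}.
Hence the action is isometric at all times.

Now let $M$ be any orientable $\kappa$-solution that is not a quotient of the round sphere.
The orientable flows in \ref{P_split} are rotationally symmetric, so we may assume that the sectional curvature is positive.
If $M$ is non-compact, then it is diffeomorphic to $\R^3$ by the soul theorem, and we are done.

If $M$ is compact, then its universal cover $\widetilde M$ is a compact $\kappa$-solution that is not round.
By the first part, $\widetilde M$ is a warped product over an interval $(0,L)$, closed up by two poles.
It is not homogeneous, since the curvature at the poles is isotropic.
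So the identity component of its isometry group has no open orbit.
It therefore preserves each sphere $\{r\}\times S^2$, and so it equals $SO(3)$.
Consequently the deck group normalizes $SO(3)$ and permutes the poles.
As it acts freely, it is either trivial or generated by an involution $(r,x)\mapsto(L-r,Tx)$, where $T\in O(3)$ satisfies $T^2=1$ and has no fixed point on $S^2$.
Thus $T=-1$, the involution commutes with $O(3)$, and the action descends to $M$ with 2-spheres as principal orbits.
\end{proof}

\begin{thebibliography}{LQSW26}

\bibitem[AC05]{AC}
G.~Anderson and B.~Chow, \emph{A pinching estimate for solutions of the linearized Ricci flow system on 3-manifolds}, Calc. Var. Partial Differential Equations \textbf{23} (2005), 1--12.

\bibitem[BK21]{BK}
R.~H. Bamler and B.~Kleiner, \emph{On the rotational symmetry of 3-dimensional $\kappa$-solutions}, J. Reine Angew. Math. \textbf{779} (2021), 37--55.

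\bibitem[BK22]{BKstab}
R.~H. Bamler and B.~Kleiner, \emph{Uniqueness and stability of Ricci flow through singularities}, Acta Math. \textbf{228} (2022), 1--215.

\bibitem[BL26]{BL}
R.~H. Bamler and Y.~Lai, \emph{Cylindrical Ricci flows and the PDE--ODI principle}, arXiv:2611.29246.

\bibitem[Bre13]{Bre13}
S.~Brendle, \emph{Rotational symmetry of self-similar solutions to the Ricci flow}, Invent. Math. \textbf{194} (2013), 731--764.

\bibitem[Bre20]{Bre20}
S.~Brendle, \emph{Ancient solutions to the Ricci flow in dimension 3}, Acta Math. \textbf{225} (2020), 1--102.

\bibitem[BC19]{BC}
S.~Brendle and K.~Choi, \emph{Uniqueness of convex ancient solutions to mean curvature flow in $\R^3$}, Invent. Math. \textbf{217} (2019), 35--76.

\bibitem[BDS21]{BDS}
S.~Brendle, P.~Daskalopoulos and N.~\v Se\v sum, \emph{Uniqueness of compact ancient solutions to three-dimensional Ricci flow}, Invent. Math. \textbf{226} (2021), 579--651. For the symmetry statement see also S.~Brendle, arXiv:1904.07835.

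\bibitem[CZ06]{CZ}
B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. \textbf{74} (2006), 119--154.

\bibitem[DM04]{DM}
R.~G. Dur\'an and M.~A. Muschietti, \emph{The Korn inequality for Jones domains}, Electron. J. Differential Equations (2004), no.~127.

\bibitem[Ham82]{Ham82}
R.~S. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. \textbf{17} (1982), 255--306.

\bibitem[Ham97]{Ham97}
R.~S. Hamilton, \emph{Four-manifolds with positive isotropic curvature}, Comm. Anal. Geom. \textbf{5} (1997), 1--92.

\bibitem[KL08]{KL}
B.~Kleiner and J.~Lott, \emph{Notes on Perelman's papers}, Geom. Topol. \textbf{12} (2008), 2587--2855.

\bibitem[Kot10]{Kot}
B.~Kotschwar, \emph{Backwards uniqueness for the Ricci flow}, Int. Math. Res. Not. (2010), 4064--4097.

\bibitem[LQSW26]{LQSW}
W.-Q. Li, Y.~Qu, X.~Song and L.~Wu, \emph{On the classification of four-dimensional $\kappa$-solutions to the Ricci flow}, arXiv:2612.33116.

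\bibitem[MT07]{MT}
J.~Morgan and G.~Tian, \emph{Ricci flow and the Poincar\'e conjecture}, Clay Mathematics Monographs, vol.~3, Amer. Math. Soc., 2007.

\bibitem[Per02]{Per1}
G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[Per03]{Per2}
G.~Perelman, \emph{Ricci flow with surgery on three-manifolds}, arXiv:math/0303109.

\bibitem[Ye08]{Ye}
R.~Ye, \emph{On the $l$-function and the reduced volume of Perelman I}, Trans. Amer. Math. Soc. \textbf{360} (2008), 507--531.

\end{thebibliography}

\end{document}
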